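\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fv}{\mathfrak v}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The theorem of supports on Lie groups]{Convolution on Lie groups: the theorem of supports}
\author{Claude}
\date{Autonomous unpublished manuscript}

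\begin{abstract}
The convolution of two compactly supported distributions $f$ and $g$ on a Lie group is supported in the product of their supports. It can have a smaller support, and if the group has a non-trivial compact subgroup it can vanish altogether.

We prove a theorem of Titchmarsh--Lions type for every Lie group: the support of $f*g$ and the product of the supports have the same geodesic convex hull, provided the product lies in a certain neighborhood of the identity. In particular there are no zero divisors of small support, a property which characterizes Lie groups among locally compact groups. For a matrix group, $f*g\neq0$ as soon as the product of the supports is non-empty and consists of matrices with positive definite real part.
\end{abstract}
\maketitle

\section{Introduction.}
\noindent
Let $G$ be a Lie group, and let $f$ and $g$ be distributions on $G$ with compact support. For $G=\R^n$ the theorem of supports, due to Titchmarsh \cite{Tit} for $n=1$ and to Lions \cite{Lions} in general, asserts that
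\begin{equation}\label{e: Lions}
\conv\supp(f*g)=\conv(\supp f+\supp g),
\end{equation}
where $\conv$ denotes the convex hull (see \cite{Hor}, Section 4.3). The usual proofs depend on commutativity. Either they use that the Fourier--Laplace transform turns convolution into multiplication of scalar entire functions, or they reduce algebraically to the case $f=g$. For a non-abelian group the Fourier transform is operator valued, and two non-zero operators can have product zero. As an example, let $f=\delta_t-\delta_e$ on $\mathrm{SO}(3)$. However small the rotation $t$ is, every Fourier coefficient of $f$ is a singular matrix.

Earlier work on groups has mostly concerned a corollary of (\ref{e: Lions}), the absence of zero divisors. It was extended by Weiss \cite{Weiss} to locally compact abelian groups without compact subgroups, and by Garncarek \cite{Gar} to measures on simply connected supersolvable Lie groups. It is remarked in \cite{Gar} that Titchmarsh's theorem itself does not adapt neatly to general groups. The circle is treated in \cite{KK}, and for central functions on a compact group the Paley--Wiener theorem of Gonzalez \cite{Gon} makes scalar methods available. Recently Qin \cite{Qin} has excluded zero divisors for twisted convolution on $\R^{2n}$ under a cone condition, by way of an analogue of (\ref{e: Lions}) for twisted squares. We know of no counterpart of (\ref{e: Lions}) for general distributions on a semisimple group. Even for $\SU(2)$ it appears to have been unknown whether zero divisors can have arbitrarily small support.

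Here we solve the problem near the identity of an arbitrary Lie group. Convexity is understood with respect to the cosets of one-parameter subgroups. The main result is Theorem \ref{t: main}, according to which
$$\conv\supp(f*g)=\conv(\supp f\cdot\supp g)$$
whenever $\supp f\cdot\supp g$ lies in a neighborhood of $e$ that depends only on $G$. Some restriction is necessary, since every non-trivial compact subgroup produces zero divisors. The theorem is derived from Theorem \ref{t: exposed}, in which the supports may have any size. From the latter we also obtain $f*g\neq0$ on an explicit domain in $\GL(n,\C)$, which does not shrink with $n$ (Corollary \ref{c: linear}), and the full analogue of (\ref{e: Lions}) on simply connected two-step nilpotent groups and on the open hemisphere of $\SU(2)$ (Corollary \ref{c: flat}).

The proof takes place in a local complexification of the group. We evaluate a Hermitian form with a large parameter on $f*g$, and regroup the four variables so that it becomes a Hermitian form in $f\otimes\bar g$. Geodesic convexity turns out to make the Levi form of the new phase positive definite. For $G=\R^n$ the new kernel is Gaussian and exactly of positive type, and the regrouping is an identity of the kind found by Tr\`eves \cite{Tre} and by Newman and Shapiro \cite{NS}. In general we show that it is of positive type up to an exponentially small error. For this we use the local reproducing formula of Sj\"ostrand \cite{Sj}, in the form given by Berman, Berndtsson and Sj\"ostrand \cite{BBS}.

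\section{Basic notation}
\noindent
Throughout, $G$ is a real Lie group, not necessarily connected, with Lie algebra $\fg$ and identity $e$. The space $\cE'(G)$ of compactly supported distributions is the dual of $C^\infty(G)$. The conjugate $\bar f$ is defined by $\langle\bar f,u\rangle=\overline{\langle f,\bar u\rangle}$, and convolution by
$$\langle f*g,u\rangle=\langle f(x)\otimes g(y),u(xy)\rangle .$$
For non-zero $f,g\in\cE'(G)$ we shall always write
$$A=\supp f,\qquad B=\supp g.$$
Then $AB$ is compact and contains $\supp(f*g)$.

By a {\it geodesic} we mean a curve $t\mapsto x\exp tX$, where $x\in G$ and $X\in\fg$. Left and right translations both carry geodesics to geodesics. The Hessian at $x$ of a real $C^2$ function $\varphi$ is the quadratic form
$$\Hess_x\varphi(X)=\frac{d^2}{dt^2}\Big|_{t=0}\varphi(x\exp tX).$$
At $x=e$ this is the ordinary Hessian in exponential coordinates. We call $\varphi$ {\it convex}, respectively {\it strictly convex}, if its Hessian is everywhere positive semidefinite, respectively positive definite.

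\begin{defi}\label{d: exposed}
A point $c$ of a set $S\subset G$ is {\it strongly exposed} if there is a real $C^2$ function $\varphi$ near $c$ such that $\Hess_c\varphi$ is positive definite and $\varphi(x)\le\varphi(c)$ for all $x\in S$ near $c$.
\end{defi}

\begin{defi}\label{d: domain}
A {\it convex domain} is an open set $\Omega\subset G$, together with a set $\fv=-\fv\subset\fg$ on which $\exp$ is injective, such that the following holds. For all $x,y\in\Omega$ there exists $X\in\fv$ with $y=x\exp X$ and $x\exp tX\in\Omega$ for $0\le t\le1$.
\end{defi}

This arc is called the {\it segment} from $x$ to $y$. A subset of $\Omega$ is {\it convex} if it contains the segment between any two of its points. For $S\subset\Omega$ we denote by $\conv S$ the smallest relatively closed convex subset of $\Omega$ containing $S$.

Supports will be detected by means of the following classical fact.

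\begin{lemma}\label{l: Laplace}
Let $\mu\in\cE'(\R^d)$, let $P$ be a real smooth function near $\supp\mu$, and let $\beta\in\R$. Assume that for every polynomial $v$
$$\langle\mu,ve^{\tau P}\rangle=O(e^{-\beta\tau}),\qquad\tau\to+\infty .$$
Then $P\le-\beta$ on $\supp\mu$.
\end{lemma}

\begin{proof}
Let $\nu\in\cE'(\R)$ be the image of $v\mu$ under $P$. The entire function $F(\zeta)=e^{\beta\zeta}\langle\nu(t),e^{\zeta t}\rangle$ is of exponential type. It is polynomially bounded on the imaginary axis and bounded on the positive real axis. By the Phragm\'en--Lindel\"of principle, applied in two quadrants, it is polynomially bounded for $\Re\zeta\ge0$. The Paley--Wiener--Schwartz theorem (\cite{Hor}, Thm.\ 7.3.1) now gives $\supp\nu\subset(-\infty,-\beta]$. Thus $\langle\mu,v\,\chi(P)\rangle=0$ for all $\chi\in C_c^\infty((-\beta,\infty))$ and all $v$. Since polynomials are dense in $C^\infty(\R^d)$, it follows that $\chi(P)\mu=0$ for all such $\chi$.
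\end{proof}

\section{A local reproducing formula}\label{s: reproducing}
\noindent
This section contains the complex analysis that we need. The formula in Lemma \ref{l: reproducing} is essentially that of \cite{BBS}, Section 2. We include a proof, because we must control the amplitude and the size of the domain.

For $Z,W\in\C^d$ let $Z\cdot W=\sum Z_jW_j$. Let $\psi(Z,W)$ be holomorphic near the origin of $\C^d\times\C^d$. We assume that $\psi$ is symmetric in $Z$ and $W$, that it is real for real arguments, that $\psi(Z,0)=0$, and that the matrix $\psi''=(\partial^2\psi/\partial Z_j\partial W_k)$ equals $I$ at the origin. Then $\overline{\psi(Z,\bar V)}=\psi(V,\bar Z)$, and $\Phi(V)=\psi(V,\bar V)$ is real.

Fix $0<\eta\le1/100$ with $(1+\eta)^d-1\le\frac12 4^{-d}$. Then fix a ball $D=\{|Z|<\rho\}$ such that $\psi$ is holomorphic near $\bar D\times\bar D$ and $\|\psi''-I\|\le\eta$ there. By integrating $\psi''$ we see that
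$$\psi(Z,W)-\psi(Z,W')-\psi(Z',W)+\psi(Z',W')$$
differs from $(Z-Z')\cdot(W-W')$ by at most $\eta|Z-Z'||W-W'|$. In particular, for $Z,V\in D$,
\begin{equation}\label{e: size}
|\psi(Z,\bar V)|\le1.01|Z||V|,\qquad 0.99|V|^2\le\Phi(V)\le1.01|V|^2,
\end{equation}
and
\begin{equation}\label{e: Gauss}
2\Re\psi(Z,\bar V)-\Phi(Z)-\Phi(V)\le-\tfrac12|Z-V|^2 .
\end{equation}

For $\tau\ge1$ let $\cH_\tau$ be the Hilbert space of holomorphic functions on $D$ with
$$\|u\|^2=\int_D|u(V)|^2e^{-\tau\Phi(V)}\,dV<\infty,$$
where $dV$ is Lebesgue measure. The letter $C$ will denote constants independent of $\tau$ and $u$. For a bounded continuous function $a(Z,V)$ on $D\times D$, holomorphic in $Z$, we define
$$T_au(Z)=\Big(\frac\tau\pi\Big)^d\int_De^{\tau(\psi(Z,\bar V)-\Phi(V))}a(Z,V)u(V)\,dV .$$

\begin{lemma}\label{l: Schur}
The operator $T_a$ maps $\cH_\tau$ into itself with norm at most $4^d\sup|a|$.
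\end{lemma}

\begin{proof}
Clearly $T_au$ is holomorphic. After conjugation by $e^{-\tau\Phi/2}$ the kernel is bounded by $\sup|a|\,(\tau/\pi)^de^{-\tau|Z-V|^2/4}$, according to (\ref{e: Gauss}). The integral of this function over $\C^d$ is $4^d\sup|a|$, and Young's inequality applies.
\end{proof}

The amplitude we shall use is obtained as follows. Let
$$\theta(Z,V,W)=\int_0^1(\partial_1\psi)(V+t(Z-V),W)\,dt\in\C^d,$$
where $\partial_1$ is the gradient in the first argument. Then
\begin{equation}\label{e: division}
\theta(Z,V,W)\cdot(Z-V)=\psi(Z,W)-\psi(V,W).
\end{equation}
Moreover $\theta(Z,V,0)=0$ and $\|\partial\theta/\partial W-I\|\le\eta$, so that $|\theta-W|\le\eta|W|$. The function
$$J(Z,V)=\det(\partial\theta/\partial W)(Z,V,\bar V)$$
is holomorphic in $Z$ and satisfies $|J-1|\le\frac124^{-d}$. Hence
\begin{equation}\label{e: half}
\|T_Ju-T_1u\|\le\tfrac12\|u\|,\qquad u\in\cH_\tau .
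\end{equation}

\begin{lemma}\label{l: reproducing}
For $u\in\cH_\tau$ and $|Z|\le\rho/100$ we have
$$|u(Z)-T_Ju(Z)|\le Ce^{-\tau\rho^2/4}\|u\|.$$
\end{lemma}

\begin{proof}
Let $D'=\{|V|\le0.9\rho\}$. The mean value inequality and (\ref{e: size}) give
\begin{equation}\label{e: sup}
\sup_{D'}|u|\le Ce^{0.51\tau\rho^2}\|u\|.
\end{equation}
For $V\in D\setminus D'$ we have $\Re\psi(Z,\bar V)-\frac12\Phi(V)\le-0.39\rho^2$ by (\ref{e: size}). By the Cauchy--Schwarz inequality, this region contributes $O(\tau^de^{-0.39\tau\rho^2})\|u\|$ to $T_Ju(Z)$.

To treat the integral over $D'$, we fix $Z$ and consider the form
$$\omega=u(V)e^{\tau\xi\cdot(Z-V)}\,d\xi_1\wedge dV_1\wedge\dots\wedge d\xi_d\wedge dV_d$$
on $D\times\C^d$. It is holomorphic of top degree, hence closed. For $0\le\sigma\le1$ put
$$\xi_\sigma(V)=\sigma\,\theta(Z,V,\bar V)+(1-\sigma)(\bar V-\bar Z).$$
The integral of $\omega$ over the graph of $\xi_\sigma|_{D'}$ is $(2i)^dI_\sigma$, where
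$$I_\sigma=\int_{D'}u(V)e^{\tau\xi_\sigma(V)\cdot(Z-V)}\det(\partial\xi_\sigma/\partial\bar V)\,dV .$$
By (\ref{e: division}), $(\tau/\pi)^dI_1$ is the contribution of $D'$ to $T_Ju(Z)$. Since $|\xi_\sigma(V)-\bar V|\le\rho/100$, we have
$$\Re\xi_\sigma(V)\cdot(Z-V)\le-0.79\rho^2,\qquad V\in\partial D'.$$
Stokes' theorem on $[0,1]\times D'$ therefore shows that
$$|I_1-I_0|\le Ce^{-0.79\tau\rho^2}\sup_{D'}|u|.$$
Finally, $I_0=\int_{D'}u(V)e^{-\tau|V-Z|^2}dV$. With an error of the same size we may replace $D'$ by the ball $|V-Z|<0.89\rho$, which it contains. The mean value property then gives
$$|I_0-(\pi/\tau)^du(Z)|\le Ce^{-0.79\tau\rho^2}\sup_{D'}|u|.$$
In view of (\ref{e: sup}), the total error is $O(\tau^de^{-0.28\tau\rho^2})\|u\|$.
\end{proof}

\section{A lower bound for Hermitian forms}
\noindent
We now show that a kernel $e^{\tau\Psi}$ with positive Levi form cannot be exponentially small on a distribution whose support is small and contains the origin.

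\begin{prop}\label{p: lower bound}
Let $\Psi(s,t)$ be a real valued, real analytic function near the origin of $\R^d\times\R^d$. Assume that $\Psi(s,t)=\Psi(t,s)$, that $\Psi(0,0)=0$, and that the matrix $(\partial^2\Psi/\partial s_j\partial t_k)(0,0)$ is positive definite. Then there is a neighborhood $N$ of $0$ in $\R^d$ with the following property.

If $\mu\in\cE'(N)$ and $0\in\supp\mu$, then there is no $\alpha>0$ for which
$$Q(\tau)=\langle\mu(s)\otimes\bar\mu(t),e^{\tau\Psi(s,t)}\rangle$$
is $O(e^{-\alpha\tau})$ as $\tau\to+\infty$.
\end{prop}

\begin{proof}
After a real linear change of variables the matrix is $I$. Put $P(s)=\Psi(s,0)$. The holomorphic extension of
$$\psi(s,t)=\Psi(s,t)-P(s)-P(t)$$
satisfies the assumptions of Section \ref{s: reproducing}, whose notation we adopt. Let $N=\{|s|<\epsilon\}$, where $\epsilon\le\rho/200$ is so small that $\Psi$ is analytic near $\bar N\times\bar N$ and $|P|\le\rho^2/10$ on $\bar N$.

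Define $\ell(u)=\langle\mu,e^{\tau P}u\rangle$ for $u\in\cH_\tau$. Since $\mu$ has finite order, Cauchy's estimates give
\begin{equation}\label{e: ell}
|\ell(u)|\le Ce^{\tau\rho^2/8}\sup_{|Z|\le\rho/100}|u(Z)|.
\end{equation}
In particular $\ell$ is continuous, so there exists $k\in\cH_\tau$ with
$$\ell(u)=\int_Du\,\bar k\,e^{-\tau\Phi}\,dV,\qquad u\in\cH_\tau .$$
For real $s\in N$ we have $\psi(s,\bar V)=\overline{\psi(V,s)}$, and hence
$$T_1k(s)=(\tau/\pi)^d\,\overline{\ell(e^{\tau\psi(\,\cdot\,,s)})}=(\tau/\pi)^d\langle\bar\mu(t),e^{\tau(P(t)+\psi(t,s))}\rangle .$$
It follows that
$$\ell(T_1k)=(\tau/\pi)^dQ(\tau).$$

We apply $\ell$ to the decomposition $k=T_1k+(T_Jk-T_1k)+(k-T_Jk)$. The second term is estimated by (\ref{e: half}), and the third by Lemma \ref{l: reproducing} and (\ref{e: ell}). This yields
$$\|k\|^2\le(\tau/\pi)^d|Q(\tau)|+\tfrac12\|k\|^2+Ce^{-\tau\rho^2/8}\|k\|,$$
and therefore
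$$\|k\|^2\le4(\tau/\pi)^d|Q(\tau)|+Ce^{-\tau\rho^2/4}.$$

Suppose that $Q(\tau)=O(e^{-\alpha\tau})$ with $\alpha>0$. Then $\|k\|=O(e^{-\beta\tau})$ for some $\beta>0$. Since $\Phi\ge0$, the norm in $\cH_\tau$ of a fixed polynomial $v$ is bounded in $\tau$. Thus $\langle\mu,ve^{\tau P}\rangle=\ell(v)=O(e^{-\beta\tau})$, with the same $\beta$ for all $v$. By Lemma \ref{l: Laplace}, $P\le-\beta$ on $\supp\mu$. This is impossible, because $0\in\supp\mu$ and $P(0)=0$.
\end{proof}

\section{Exposed points belong to the support}
\noindent
We return to the group. The following theorem is the central step of the paper.

\begin{thm}\label{t: exposed}
Let $f,g\in\cE'(G)$, and let $c$ be a strongly exposed point of $AB$. Assume that there is only one pair $(a,b)\in A\times B$ with $c=ab$. Then $c\in\supp(f*g)$.
\end{thm}

\begin{proof}
The case $\dim G=0$ is trivial, so let $n=\dim G>0$. By translating $f$ on the left and $g$ on the right we may assume that $a=b=c=e$. We use exponential coordinates near $e$ and identify $\fg$ with $\R^n$. The multiplication is then a real analytic map
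$$m(x,y)=x+y+\tfrac12[x,y]+O((|x|+|y|)^3).$$

Let $\varphi$ be as in Definition \ref{d: exposed}, with $\varphi(0)=0$. We subtract a small positive multiple of $|z|^2$ from its second order Taylor polynomial. The result is a polynomial
$$q(z)=\xi(z)+\tfrac12H(z,z),$$
with $\xi$ linear and $H$ symmetric and positive definite, such that
\begin{equation}\label{e: q negative}
q(z)<0\quad\hbox{for all }z\neq0\hbox{ in }AB\hbox{ sufficiently near }0 .
\end{equation}
For a constant $L>0$, to be chosen in a moment, put
$$\kappa(z,w)=q(z)+q(w)-\tfrac L2|z-w|^2 .$$
For $s=(s_1,s_2)$ and $t=(t_1,t_2)$ near $0$ in $\R^n\times\R^n$ we define
$$\Psi(s,t)=\kappa\big(m(s_1,t_2),\,m(t_1,s_2)\big).$$
This function is real analytic and symmetric, and it vanishes at the origin. The part of its Taylor series which is bilinear in $s$ and $t$ is
$$H(s_1,t_2)+H(t_1,s_2)+\tfrac12\xi([s_1,t_2]+[t_1,s_2])+L\,(s_1-s_2)\cdot(t_1-t_2).$$
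With $t=s$ and $s_2=s_1+w$ this becomes
$$2H(s_1,s_1)+2H(s_1,w)+\xi([s_1,w])+L|w|^2,$$
which is positive definite in $(s_1,w)$ when $L$ is large. We fix such an $L$, and let $N\subset\R^{2n}$ be the neighborhood given by Proposition \ref{p: lower bound}.

Next we localize. Let $\chi$ be a smooth function of small support which equals $1$ on an open neighborhood $U$ of $e$. The distribution
$$f*g-(\chi f)*(\chi g)=((1-\chi)f)*g+(\chi f)*((1-\chi)g)$$
is supported in $(A\setminus U)B\cup A(B\setminus U)$. This compact set does not contain $e$, because the representation of $e$ is unique. We may therefore replace $f$ and $g$ by $\chi f$ and $\chi g$. Thus we can assume that $A\times B\subset N$, and that the inequality in (\ref{e: q negative}) holds on all of $AB\setminus\{0\}$.

Let $h=f*g$, and suppose that $0\notin\supp h$. Then there exists $\alpha>0$ such that $q\le-\alpha$ near $\supp h$. Hence $\kappa\le-2\alpha$ near $\supp h\times\supp h$, and since $h$ has finite order,
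$$Q(\tau):=\langle h(z)\otimes\bar h(w),e^{\tau\kappa(z,w)}\rangle=O(e^{-\alpha\tau}).$$
On the other hand, by the definition of convolution,
$$Q(\tau)=\big\langle f(x)\otimes g(y)\otimes\bar f(x')\otimes\bar g(y'),\,e^{\tau\kappa(m(x,y),\,m(x',y'))}\big\rangle .$$
We regroup the variables as $s=(x,y')$ and $t=(x',y)$. With $\mu=f\otimes\bar g$ this gives
$$Q(\tau)=\langle\mu(s)\otimes\bar\mu(t),e^{\tau\Psi(s,t)}\rangle .$$
As $0\in\supp\mu=A\times B\subset N$, this contradicts Proposition \ref{p: lower bound}.
\end{proof}

\section{Convolution in convex domains}
\noindent
In a convex domain the uniqueness required in Theorem \ref{t: exposed} can be deduced from convexity. The argument is a version of the one by which Bowditch \cite{Bow} obtains unique products from extreme points.

\begin{lemma}\label{l: maximum}
Let $\Omega$ be a convex domain, and let $f,g\in\cE'(G)$ be non-zero with $AB\subset\Omega$. Let $u\colon\Omega\to\R$ be continuous and put $u_0=\max_{AB}u$. Assume that every $p\in\Omega$ with $u(p)\ge u_0$ is a strongly exposed point of $\{u\le u(p)\}$. Then every $c\in AB$ with $u(c)=u_0$ belongs to $\supp(f*g)$.
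\end{lemma}

\begin{proof}
Since $AB\subset\{u\le u(c)\}$, the point $c$ is strongly exposed in $AB$. Suppose that $c=ab=a'b'$ for two different pairs in $A\times B$. Then $k=b^{-1}a^{-1}a'b$ is different from $e$, and both
$$ck=a'b\qquad\hbox{and}\qquad ck^{-1}=ab'$$
belong to $AB$. The segments from $c$ to these points are given by elements $X,Y\in\fv$ with $\exp X=k$ and $\exp Y=k^{-1}$. Since $\exp$ is injective on $\fv=-\fv$, we have $Y=-X\ne0$. Hence $\gamma(t)=c\exp tX$ lies in $\Omega$ for $|t|\le1$.

The function $u\circ\gamma$ equals $u_0$ at $t=0$ and is at most $u_0$ at $t=\pm1$. Its maximum over $[-1,1]$ is therefore attained at an interior point $t_0$, and $p=\gamma(t_0)$ satisfies $u(p)\ge u_0$. Let $\varphi$ be a function which exposes $p$ in $\{u\le u(p)\}$. Then $\varphi\circ\gamma$ has a local maximum at $t_0$, although its second derivative there is positive. Thus the representation of $c$ is unique, and Theorem \ref{t: exposed} applies.
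\end{proof}

\begin{thm}\label{t: convex functions}
Let $\Omega$ be a convex domain on which there exists a strictly convex function. If $f,g\in\cE'(G)$ are non-zero and $AB\subset\Omega$, then $f*g\neq0$, and
$$\max_{\supp(f*g)}\varphi=\max_{AB}\varphi$$
for every convex function $\varphi\in C^2(\Omega)$.
\end{thm}

\begin{proof}
Let $\varphi_0$ be strictly convex. Apply Lemma \ref{l: maximum} to $u=\varphi+\epsilon\varphi_0$, and let $\epsilon\downarrow0$.
\end{proof}

A large domain of this kind exists in the general linear group. For a complex matrix $x$ we write $\Re x=\frac12(x+x^*)$. The first assertion below is known from the theory of geometric means of accretive matrices, see \cite{Dru} and \cite{RMF}.

\begin{lemma}\label{l: accretive}
The set $\Omega=\{x\mid\Re x\hbox{ is positive definite}\}$ is a convex domain in $\GL(n,\C)$. The function $\varphi_0(x)=\tr((\Re x)^{-1})$ is strictly convex on it.
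\end{lemma}

\begin{proof}
The set $\Omega$ is an open convex cone of invertible matrices, and it is stable under inversion. Let $\fv$ consist of the matrices whose eigenvalues have imaginary part in $(-\pi,\pi)$. If $x,y\in\Omega$, then $y+\lambda x$ is invertible for all $\lambda\ge0$. Hence $z=x^{-1}y$ has a principal logarithm $X\in\fv$. For $0<t<1$ the integral formula for $z^t$ gives
$$x\exp tX=\frac{\sin\pi t}\pi\int_0^\infty\lambda^{t-1}(x^{-1}+\lambda y^{-1})^{-1}\,d\lambda,$$
and this belongs to $\Omega$.

Now let $x\in\Omega$ and $X\ne0$, and put $Y=xX$. Let $S,S',S''$ be the value and the first two derivatives of $\Re(x\exp tX)$ at $t=0$. Then $S'=\Re Y$, $S''=\Re(Yx^{-1}Y)$, and
$$\Hess_x\varphi_0(X)=\tr(S^{-1}ES^{-1}),\qquad E=2S'S^{-1}S'-S''.$$
For $v\in\C^n$ let $w=x^{-1}Yv$. Since $Y^*v=2S'v-xw$, we have
$$\langle S''v,v\rangle=\Re\langle w,Y^*v\rangle=2\Re\langle w,S'v\rangle-\langle Sw,w\rangle .$$
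Therefore
$$\langle Ev,v\rangle=|S^{-1/2}S'v|^2+|S^{1/2}w-S^{-1/2}S'v|^2 .$$
This vanishes only if $w=0$, that is, only if $Yv=0$. Thus $E$ is positive semidefinite and non-zero, and the trace is positive.
\end{proof}

\begin{cor}\label{c: linear}
Let $G$ be a closed subgroup of $\GL(n,\C)$, and let $f,g\in\cE'(G)$ be non-zero. If $\Re(xy)$ is positive definite for all $x\in A$ and $y\in B$, then $f*g\neq0$. This applies in particular in each of the following cases.
\begin{enumerate}
\item[(a)] $\|x-1\|<\sqrt2-1$ in operator norm for all $x\in A\cup B$.
\item[(b)] $G\subset\mathrm U(n)$, and the eigenvalues of the elements of $A$ and $B$ have arguments in $[-\alpha,\alpha]$ and $[-\beta,\beta]$, respectively, with $\alpha+\beta<\pi/2$.
\end{enumerate}
\end{cor}

\begin{proof}
Regard $f$ and $g$ as distributions on $\GL(n,\C)$, and apply Theorem \ref{t: convex functions} and Lemma \ref{l: accretive}. In case (a) we have $\|xy-1\|<1$. In case (b) the real angle between $v$ and $xyv$ is at most $\alpha+\beta$, for every $v\neq0$.
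\end{proof}

\section{The convex hulls agree}
\noindent
In order to pass from convex functions to convex hulls, we must separate a convex set from an outside point by a function to which Lemma \ref{l: maximum} applies. The distance from the set need not be convex. As in Kendall's work on the hemisphere \cite{Ken}, we correct it by dividing by a concave function.

We use exponential coordinates near $e$ and a Euclidean structure on $\fg$. In these coordinates the geodesics satisfy an equation $\gamma''=-\Gamma_\gamma(\gamma',\gamma')$, where $\Gamma_x$ is a symmetric bilinear map depending smoothly on $x$. In terms of the coordinate velocity $v$ of the geodesic, the Hessian is
$$\Hess_x\varphi(v)=\varphi''(x)(v,v)-\varphi'(x)\Gamma_x(v,v).$$
Fix a ball $\fv$ around $0$ on which $\exp$ is a diffeomorphism. Fix also a closed coordinate ball $\Omega_0$ around $0$, so small that $p^{-1}y\in\exp\fv$ for all $p,y\in\Omega_0$, and that the Hessian of $|x|^2$ is at least $|v|^2$ on $\Omega_0$.

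Let $\Omega=\{|x|<r\}$. For small $r$, the geodesic arcs $p\exp(t\log(p^{-1}y))$, $0\le t\le1$, between points $p,y\in\Omega$ stay in $\Omega_0$. By convexity of $|x|^2$ they then stay in $\Omega$. Hence $\Omega$ is a convex domain, $|x|^2$ is strictly convex on it, and the balls $\{|x|\le r'\}$ with $r'<r$ are convex subsets.

\begin{lemma}\label{l: barrier}
If $r$ is sufficiently small, the following holds for every non-empty compact convex set $K\subset\Omega$. Let
$$u(x)=\frac{\dist(x,K)^2}{r^2-|x|^2},\qquad x\in\Omega,$$
where $\dist$ is the Euclidean distance. Then every $c\in\Omega\setminus K$ is a strongly exposed point of $\{u\le u(c)\}$.
\end{lemma}

\begin{proof}
For $p,y\in\Omega_0$ let $V_p(y)$ be the coordinate velocity at $t=0$ of the curve $p\exp(t\log(p^{-1}y))$. It depends smoothly on $p$ and $y$. Choose $M\ge1$ which bounds the second derivative of $V_p$ on $\Omega_0$ for all $p\in\Omega_0$, and which is also a Lipschitz constant for $\Gamma$ on $\Omega_0$. We require that $r\le1/(4M)$.

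Let $p\in K$ be a point nearest to $c$, and write $c-p=\delta\nu$ with $\delta>0$ and $|\nu|=1$. Then $\delta M\le\frac12$. Put $\lambda(y)=\nu\cdot V_p(y)$. This function is linear along the geodesics through $p$, and thus
\begin{equation}\label{e: lambda}
\lambda(p)=0,\qquad\lambda'(p)=\nu,\qquad\lambda''(p)(v,v)=\nu\cdot\Gamma_p(v,v).
\end{equation}
For $y\in K$ the segment from $p$ to $y$ lies in $K$, so the distance from $c$ along it is least at $p$. It follows that $\lambda\le0$ on $K$.

Let $x$ be so close to $c$ that $x'=x-\delta\nu\in\Omega$, and note that $x'-p=x-c$. Let $y\in K$ and $t=|x'-y|$. Taylor's formula at $x'$ gives
$$0\ge\lambda(y)\ge\lambda(x')-\nu\cdot(x'-y)-M|x-c|\,t-\tfrac12Mt^2 .$$
Consequently
\begin{align*}
|x-y|^2&=\delta^2+2\delta\,\nu\cdot(x'-y)+t^2\\
&\ge\delta^2+2\delta\lambda(x')-2\delta M|x-c|\,t+\tfrac12t^2\\
&\ge\delta^2+2\delta\lambda(x-\delta\nu)-2\delta^2M^2|x-c|^2=:b(x).
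\end{align*}
Thus $b\le\dist(\,\cdot\,,K)^2$ near $c$, with equality at $c$. By (\ref{e: lambda}),
$$\Hess_cb(v)=2\delta\,\nu\cdot(\Gamma_p-\Gamma_c)(v,v)-4\delta^2M^2|v|^2\ge-6M^2\delta^2|v|^2 .$$

Now let $\varphi(x)=b(x)-u(c)(r^2-|x|^2)$. Then $\varphi(c)=0$, and $\varphi(x)\le0$ for all $x$ near $c$ with $u(x)\le u(c)$. Since $\delta^2\le u(c)r^2$, we obtain
$$\Hess_c\varphi(v)\ge u(c)(1-6M^2r^2)|v|^2,$$
which is positive definite.
\end{proof}

We have now everything needed for the theorem of supports.

\begin{thm}\label{t: main}
Every Lie group $G$ has a convex domain $\Omega$ containing $e$ with the following property. If $f,g\in\cE'(G)$ and $\supp f\cdot\supp g\subset\Omega$, then
$$\conv\supp(f*g)=\conv(\supp f\cdot\supp g).$$
\end{thm}

\begin{proof}
Let $\Omega$ be as in Lemma \ref{l: barrier}. We may assume that $f$ and $g$ are non-zero, and then $f*g\neq0$ by Theorem \ref{t: convex functions}. The set $K=\conv\supp(f*g)$ is thus non-empty. It is compact, since $AB$ is contained in a ball $\{|x|\le r'\}$ with $r'<r$.

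Suppose that $AB\not\subset K$. The function $u$ of Lemma \ref{l: barrier} then has a positive maximum on $AB$, attained at a point $c\notin K$. By Lemma \ref{l: maximum} we have $c\in\supp(f*g)\subset K$, a contradiction. Hence $\conv(AB)\subset K$. The opposite inclusion follows from $\supp(f*g)\subset AB$.
\end{proof}

The first corollary is a local counterpart, without commutativity, of the theorem of Weiss \cite{Weiss}.

\begin{cor}\label{c: Lie}
A locally compact group is a Lie group if and only if it has a neighborhood $U$ of $e$ such that $f*g\neq0$ for all non-zero continuous functions $f$ and $g$ with compact support in $U$.
\end{cor}

\begin{proof}
For a Lie group, choose $U$ with $U^2\subset\Omega$. Conversely, let $U$ be a neighborhood of $e$ in a group which is not a Lie group, and let $V$ be a compact neighborhood of $e$ with $V^2\subset U$. By the theorem of Gleason and Yamabe \cite{Yam}, a locally compact group without small subgroups is a Lie group. Hence $V$ contains a non-trivial compact subgroup $K$. Let $m_K$ be its Haar measure, and let $k\in K\setminus\{e\}$. Choose a non-zero continuous function $u\ge0$, supported in $V$, whose support is disjoint from its left translate by $k$. Then $f=u*m_K$ and $g=(\delta_e-\delta_k)*u$ are non-zero and supported in $U$, and $f*g=0$.
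\end{proof}

When the geodesics can be straightened, no smallness is needed.

\begin{cor}\label{c: flat}
The conclusion of Theorem \ref{t: main} holds for every convex domain $\Omega$ which admits a diffeomorphism onto a convex open subset of $\R^n$ carrying segments to line segments. In particular it holds with $\Omega=G$ for the simply connected two-step nilpotent groups and the connected $ax+b$ group, and with $\Omega=\{\tr x>0\}$ for $G=\SU(2)$.
\end{cor}

\begin{proof}
We work in the given coordinates, in which $\conv$ is the ordinary closed convex hull. Let $u(x)=l(x)+\epsilon|x|^2$, where $l$ is linear and $\epsilon>0$. The acceleration of a geodesic is a multiple of its velocity, so $\Hess_cu$ is positive definite on the kernel of $u'(c)$, for every $c\in\Omega$. For large $L$ the function $\varphi=u+L(u-u(c))^2$ therefore has positive definite Hessian at $c$, and it exposes $c$ in $\{u\le u(c)\}$. We apply Lemma \ref{l: maximum} and let $\epsilon\downarrow0$. It follows that $l$ has the same maximum on $\supp(f*g)$ as on $AB$. This proves the first statement.

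In the three examples one uses exponential coordinates, the coordinates $(a,b)$, and central projection of the hemisphere, respectively.
\end{proof}

\section{Final remarks}
\noindent
Titchmarsh's original theorem concerns functions supported in a half-line, and Theorem \ref{t: exposed} contains the corresponding statement for cones. Let $\Lambda\subset\fg$ be a closed convex cone containing no line. Assume that $A$ and $B$ lie in $\exp\Lambda$, are sufficiently small, and both contain $e$. Choose a linear form $\xi$ with $\xi(x)\le-|x|$ on $\Lambda$. Then
$$\xi(m(x,y))\le-\tfrac12(|x|+|y|),\qquad x\in A,\ y\in B .$$
Hence $e$ has only one representation, and it is exposed in $AB$ by $\xi(z)+|z|^2$. We conclude that $e\in\supp(f*g)$.

In Corollary \ref{c: linear} positive definiteness cannot be relaxed to semidefiniteness. Indeed, on $\mathrm U(1)$ the measures $f=\delta_i+\delta_{-i}$ and $g=\delta_1-\delta_{-1}$ satisfy $f*g=0$ and $AB=\{\pm i\}$. By embedding $\mathrm U(1)$ in $\SU(2)$ we see likewise that the open hemisphere in Corollary \ref{c: flat} cannot be replaced by the closed one.

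Two questions are left open. First, we have not determined whether the convex hulls agree in the whole domain of Lemma \ref{l: accretive}. There we have only the equality of maxima in Theorem \ref{t: convex functions}. Secondly, one may ask for the largest open ball around $e$ which supports no pair of zero divisors. For $\SU(2)$, viewed as the unit sphere $S^3$, its radius is at least $\pi/4$ by Corollary \ref{c: linear}. It is at most $\pi/2$, since $(\delta_j+\delta_{j^{-1}})*(\delta_j-\delta_{j^{-1}})=0$ for an element $j$ of order four. We do not know the exact value.

\end{document}
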